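\documentclass[12pt]{article}
\usepackage{amsmath,amsthm,amsfonts,amssymb}
\usepackage[margin=1in]{geometry}

\title{Universal classical quadratic forms over number fields of large degree}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}

\def\ZZ{{\mathbb Z}} \def\QQ{{\mathbb Q}} \def\RR{{\mathbb R}}
\def\EE{{\mathbb E}} \def\PP{{\mathbb P}}
\def\oo{{\mathcal O}} \def\BB{{\mathcal B}} \def\dd{{\mathfrak d}}
\def\e{\varepsilon} \def\ee{{\mathbf e}}
\DeclareMathOperator\rank{rank} \DeclareMathOperator\tr{tr}

\begin{document}
\maketitle

\begin{abstract}
We prove that the minimal rank of a universal classical quadratic
lattice over a totally real number field tends to infinity with the
degree of the field.
\end{abstract}

\section{Introduction}

Let $F$ be a totally real number field of degree $d$, with embeddings
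$\sigma_1,\ldots,\sigma_d$. We write $\oo$ for its ring of integers,
$\oo^+$ for the set of totally positive integers, $\dd$ for the
different and $R$ for the regulator. The discriminant is $\delta^d$,
so that $\delta$ is the root discriminant, and we put
$N=\frac 12\log\delta$.

A quadratic lattice will mean a totally positive definite
$\oo$-lattice $L$, not necessarily free, with quadratic form $Q$ and
bilinear form $B$, where $B(x,x)=Q(x)$. It is {\em integral} if
$Q(L)\subseteq\oo$, {\em classical} if $B(L,L)\subseteq\oo$, and {\em
universal} if $Q(L)=\oo^+\cup\{ 0\}$.

The local version of universality is well understood. Criteria were
found by Xu and Zhang [XZ] over non-dyadic fields and by Beli [Be]
over dyadic fields, and He and Hu [HH] extended the latter to
$n$-universality. There is no local obstruction to universality in
rank $4$. Globally, universal lattices always exist [HKK], and the
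main problem is how large their rank has to be. Siegel [Si] showed
that a sum of squares can be universal only over $\QQ$ and
$\QQ (\sqrt 5)$. Kitaoka conjectured that only finitely many fields
have a universal classical ternary form. Kala and Yatsyna [KY] proved
this in each fixed degree, and the conjecture was recently settled by
Kala, Kominers, Oller and Yatsyna [KKOY]. The minimal rank is known
to be unbounded in suitable families of fields of any given degree
$d\geq 2$ ([BK], [Ya]). For an arbitrary field of large degree,
however, the best lower bound that we know of is the bound $4$ of
[KKOY], whose proof is specific to three variables.

In this paper we treat all ranks. We show that the fields having a
universal classical lattice of rank at most $r$ have degree bounded in
terms of $r$ (Theorem 2.1). One cannot replace ``bounded degree'' by
``finitely many'', since infinitely many real quadratic fields have a
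universal diagonal form of rank $8$ [Ki].

The proof compares two estimates for the theta function of $L$ at a
random point of the torus defined by the units of $F$. Universality
forces this function to become exponentially large early, while
correlation inequalities and the product formula force it to become
large late. We first collect the tools.

\subsection{Gaussians on lattices}

Let $\Lambda$ be a $\ZZ$-lattice in a real vector space, or a coset of
one, and let $q$ be a positive definite quadratic form. The {\em
Gaussian on} $(\Lambda,q)$ is the random vector $X\in\Lambda$ with
$\PP (X=x)$ proportional to $e^{-\pi q(x)}$. By Poisson summation, the
total mass $\sum e^{-\pi q(x)}$ of a coset is at most that of the
lattice, and the Gaussian on a lattice has a positive characteristic
function.

A function on a lattice is {\em of positive type} if it equals
$\int\cos\ell (x)\, d\nu (\ell )$ for a finite positive measure $\nu$
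on the linear forms $\ell$. Examples are the indicators of subgroups,
the functions $e^{-q'}$ with $q'$ positive semidefinite, and products
of functions of positive type.

The next lemma is proved by duplicating variables, as in Ginibre [Gi]
and in Regev and Stephens-Davidowitz [RS]. Part (i) is essentially in
[RS].

\begin{lemma}
Let $X$ be the Gaussian on a lattice $(\Lambda,q)$ and let $\ell$ be a
linear form.

(i) Let $X'$ be the Gaussian on $(\Lambda',q')$, where
$\Lambda'\subseteq\Lambda$ is a subgroup and $q'\geq q$. Then
$\EE\phi (X)\leq\EE\phi (X')$ for $\phi$ of positive type, and
$\EE\ell (X')^2\leq\EE\ell (X)^2$.

(ii) If $X''$ is the Gaussian on a coset $(\Lambda +h,q)$, then
$|\EE e^{\sqrt{-1}\ell (X'')}|\leq\EE\cos\ell (X)$.

(iii) Let $X^{(k)}$ be the Gaussian on $(\Lambda_k,q_k)$ for
$1\leq k\leq n$, where $\Lambda_k\subseteq\Lambda$ are subgroups and
$q(\sum x_k)\leq\sum q_k(x_k)$ for all real vectors $x_k$. Then
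$\EE\cos\ell (X)\leq\prod_k\EE\cos\ell (X^{(k)})$.
\end{lemma}
\begin{proof}
Take $X''$ independent of $X$ and put $U=X''+X$, $U'=X''-X$. The pair
$(U,U')$ runs over the pairs in $\Lambda +h$ that are congruent modulo
$2\Lambda$, and $q(X'')+q(X)=\frac 12(q(U)+q(U'))$. Hence, given their
common class $c$ modulo $2\Lambda$, the vectors $U,U'$ are independent
and identically distributed. If
$z_c=\EE (e^{\sqrt{-1}\ell (U)/2}\mid c)$, then the two sides of (ii)
are $|\EE z_c^2|$ and $\EE |z_c|^2$. This proves (ii).

Now take $h=0$. The covariance of $\cos\ell (X)$ and $\cos\ell'(X)$ is
$2\EE (f(U)f(U'))\geq 0$, where $f=\sin (\ell /2)\sin (\ell'/2)$. So
any two functions of positive type have nonnegative covariance. We
apply this to $\phi$ and $1_{\Lambda'}e^{-\pi (q'-q)}$ and get the
first claim of (i). The second follows from $\phi =\cos t\ell$ with
$t\to 0$.

In (iii) we may assume, by (i), that $\Lambda_k=\Lambda$ and that
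$q(z)$ is the minimum of $\sum q_k(x_k)$ subject to $\sum x_k=z$. Then
$\sum q_k(x_k)=q(\sum x_k)+q''(x_1,\ldots,x_n)$, with $q''$ positive
semidefinite. Replace $q''$ by $tq''$ and let $t\to 0$. By (i), applied
to $\Lambda^n$, this decreases the mean of $\cos\ell (\sum x_k)$. The
fibres of the sum map are cosets of one lattice, and the ratios of
their masses for $tq''$ tend to $1$. So the law of $\sum x_k$ tends to
that of $X$.
\end{proof}

If we apply (i) to $\Lambda\subseteq\frac 1n\Lambda$ and let
$n\to\infty$, we obtain the same comparison between a Gaussian on a
lattice and the continuous Gaussian on its span.

\subsection{The theta function}

Let $L$ be a classical lattice of rank $m$. For $x\in L$ let $x_i$ be
its image in the Euclidean space $L\otimes_{\sigma_i}\RR\cong\RR^m$,
so that $|x_i|^2=\sigma_i(Q(x))$. For $y\in\RR^d$ we put
$\bar y=\frac 1d\sum y_i$. If $s\in\RR$, then $y+s$ means
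$y+(s,\ldots,s)$. The standard basis of $\RR^d$ is $e_1,\ldots,e_d$.
We define
$$\theta (L,y)=\sum_{x\in L}\exp\Big(-\pi\sum_i|x_i|^2e^{-2y_i}\Big),
\qquad g(L,y)=\frac 1d\log\theta (L,y)\geq 0.$$
In rank one $\log\theta$ is the function $h^0$ of van der Geer and
Schoof [GS]. Let $X$ be the corresponding Gaussian, which we call the
Gaussian on $(L,y)$, and put
$$Y_i=e^{-y_i}X_i,\qquad C_i=2\pi\EE (Y_iY_i^t),\qquad
\lambda_i(L,y)=\tr C_i.$$
The following properties will be used throughout.

\medskip

(1) By \S1.1, the eigenvalues of $C_i$ lie in $(0,1]$. We have
$\lambda_i=\partial\log\theta /\partial y_i$, so the derivative of
$g(L,y+s)$ in $s$ is the mean $\bar\lambda (L,y+s)$ of the
$\lambda_i(L,y+s)$. Also $\theta (L,y+te_i)\leq e^{mt}\theta (L,y)$
for $t\geq 0$. Taking $t=1$, we get $\EE e^{|Y_i|^2}\leq e^m$.

\medskip

(2) There is $C=C(m)$ such that, if $FL$ is spanned by vectors
$x\in L$ with $\prod |x_i|\leq e^{hd}$, then
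$$g(L,y)\leq m(\bar y-N)+1/d\qquad\text{whenever }\bar y\geq 2N+h+C.$$
Indeed, $L$ is classical, so its covolume is at least $e^{mNd}$. By
Poisson summation it suffices to show that
$\sum_{\xi\neq 0}\exp (-\pi\sum |\xi_i|^2e^{2y_i})\leq 1$, where $\xi$
runs over the $\ZZ$-dual of $L$. For $\xi\neq 0$, one of the spanning
vectors has $0\neq B(\xi,x)\in\dd^{-1}$. So
$\prod |\xi_i|\geq e^{-(2N+h)d}$ and
$\sum |\xi_i|^2e^{2y_i}\geq e^{2C}d$. By packing, the sum is at most
$\sum_{k\geq 1}(2k+3)^{md}\exp (-\pi k^2e^{2C}d)$, which is at most
$1$ for large $C$.

\medskip

(3) Let $\Gamma$ be the lattice of the vectors
$(\log |\sigma_i\e |)_i$, with $\e\in\oo^\times$. Then $\theta$ and
the law of each $Y_i$ are $\Gamma$-periodic in $y$. We write
$y=\tau +u$, with $\bar\tau =0$, and identify $\RR^d/\Gamma$ with
$T\times\RR$. The torus $T$ has total measure $1$. For an interval $I$
we denote by $\EE_I$ and $\PP_I$ the mean and the probability for $y$
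uniform in $T\times I$.

\medskip

(4) If $\Phi :\RR^d/\Gamma\to [0,1]$ is measurable and either
nondecreasing or nonincreasing in $y_j$, then
$$\int_{T\times\RR}|\Phi (y+te_j)-\Phi (y)|\, dy\leq |t|/d.$$
Indeed, the difference has constant sign. After integrating over $T$,
translation by $te_j$ becomes translation of $u$ by $t/d$, and the
integral telescopes.

\subsection{The invariants $W(y)$ and $D(y)$}

Let $L$ be classical of rank at most $r$, and let $d$ be large in
terms of $r$. All implied constants may depend on $r$.

Among the $F$-subspaces $W$ of $FL$ that maximize
$\log\theta (L\cap W,y)-\sqrt d\,\dim W$, let $W(y)$ be one of least
dimension. (The maximum exists. Any sequence of subspaces has a
subsequence whose indicators converge pointwise to the indicator of a
subspace of no larger dimension, and then the theta functions
converge.) We put
$$L_y=L\cap W(y),\qquad m=m(y)=\dim W(y),\qquad
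D(y)=-\frac 1{2d}\sum_i\log\det C_i,$$
where the $C_i$ belong to the Gaussian on $(L_y,y)$.

\begin{lemma}
(i) $W(y)$ is unique and $\Gamma$-periodic, and $W(y)\subseteq W(y')$
if $y\leq y'$ coordinatewise. Moreover
$\PP_I(W(y+te_i)\neq W(y))\leq r|t|/(d|I|)$.

(ii) $g(L_y,y)\geq g(L,y)-r/\sqrt d$.

(iii) Let $Z$ be the exterior product of $m$ independent Gaussians on
$(L_y,y)$. Then $\PP (Z=0)\leq re^{-\sqrt d}$, and $\prod |Z_i|\geq 1$
if $Z\neq 0$. For $A\geq 1$ we have, with probability $1-O(1/A)$,
\begin{equation}\label{det}
\sum_i|Z_i|^2e^{-2my_i}\leq Ad\qquad\text{and}\qquad
\prod_i|Z_i|\leq\big( Ae^{m\bar y-D(y)}\big)^d.
\end{equation}

(iv) We have $D(y)\leq m\bar y+O(1)$, and $L_y$ satisfies the
hypothesis of \S1.2(2) with $h=\bar y+O(1)$.
\end{lemma}
\begin{proof}
(i) Let $W,W'$ be choices of $W(y),W(y')$. By Lemma 1.1(i), applied to
the indicator of $L\cap W'$,
$$\frac{\theta (L\cap W,y)}{\theta (L\cap W\cap W',y)}\leq
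\frac{\theta (L\cap (W+W'),y')}{\theta (L\cap W',y')}.$$
If $k=\dim W/(W\cap W')$ is positive, then the left side exceeds
$e^{k\sqrt d}$ and the right side does not. So $W\subseteq W'$. The
case $y=y'$ gives uniqueness, hence periodicity. The last claim is
\S1.2(4) for $\Phi =m(y)/r$.

(ii) Compare $W(y)$ with $FL$.

(iii) Each proper subspace of $W(y)$ has probability at most
$e^{-\sqrt d}$, which gives the first claim. The number
$\prod |Z_i|^2$ is the norm of a Gram determinant, which lies in
$\oo$. Finally $\EE |Z_i|^2=m!(2\pi )^{-m}e^{2my_i}\det C_i$. So with
probability $1-O(1/A)$ we have
$\sum |Z_i|^2e^{-2my_i}/\det C_i\leq Ad$. This implies \eqref{det}, by
$\det C_i\leq 1$ and the inequality of arithmetic and geometric means.

(iv) The first claim follows from (iii). For the second, note that
with positive probability the $m$ Gaussians are linearly independent
and each has $\sum |Y_i|^2=O(d)$.
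\end{proof}

\subsection{Regulators and zeta functions}

Let $\gamma$ be Euler's constant, let $\psi$ be the digamma function
and put $\delta_0=4\pi e^{1+\gamma}=60.83\ldots$. Consider a sequence
of totally real fields with $d\to\infty$ and
$\delta\to\delta_\infty<\infty$. We need three known facts.

\medskip

(1) $R^{1/d}$ is bounded. This follows from the class number formula
and the bound $(ed\log\delta /(2d-2))^{d-1}$ for the residue of
$\zeta_F$ at $1$ [Lo].

\medskip

(2) By Zimmert [Zi, Satz 3], for every $t>0$ we have
$$\liminf R^{1/d}\geq\tfrac 12\Gamma (1+t)
\exp\big( -(1+t)\psi (\tfrac{1+t}2)\big).$$
Letting $t\to 0$, we get $\liminf R^{1/d}\geq 2e^\gamma>3.562$.

\medskip

(3) We have $\delta_\infty\geq\delta_0$ and
$\limsup\zeta_F(\sigma )^{1/d}\leq (\delta_\infty /\delta_0)^{1/2}$
for every $\sigma>1$. To see this, pass to a subsequence in which, for
each $q$, the number of prime ideals of norm $q$ is $(\phi_q+o(1))d$.
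The unconditional Odlyzko--Poitou inequality, in the asymptotic form
of [TV, \S3], states that
$$\log\frac{\delta_\infty}{\delta_0}\geq
4\sum_q\phi_q\log q\sum_{k\geq 1}\frac 1{q^k+1}.$$
It remains to note that
$\lim\frac 1d\log\zeta_F(\sigma )\leq\sum\phi_q\log\frac q{q-1}$ and
that $\log\frac q{q-1}\leq 2\log q\, (\frac 1{q+1}+\frac 1{q^2+1})$
for $q\geq 2$.

\section{The main result}

\begin{theorem}
For every $r$ there is a number $d(r)$ such that no totally real
number field of degree greater than $d(r)$ has a universal classical
lattice of rank at most $r$.
\end{theorem}

{\bf Remark} For $r=3$, Theorem 2.1 and [KY, Theorem 3] give another
proof of the finiteness in Kitaoka's conjecture, valid also for
lattices that are not free. They do not give the list of fields found
in [KKOY].

\bigskip

Suppose that the theorem fails. Then there is a sequence of fields
with $d\to\infty$, each with a universal classical lattice $L$ of rank
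at most $r$. We fix such a sequence. The notation $o(\cdot )$ refers
to it, with all auxiliary parameters held fixed, and we discard
finitely many terms whenever necessary.

Lemmas 2.2--2.5 show that $\delta$ is bounded. The first one is a lower
bound for $g$ that holds at every point.

\begin{lemma}
If $N\to\infty$, then $g(L,y)\geq 2\bar y-N-o(N)$, uniformly for
$0\leq\bar y\leq N$.
\end{lemma}
\begin{proof}
Let $\BB (y)=\{ x\in L\mid |x_i|\leq e^{y_i}\text{ for all }i\}$ and
$H(y)=\frac 1d\log\#\BB (y)$, so that $g\geq H-\pi$. Let $h(u)$ be the
minimum of $H(y)$ for $\bar y=u$. It is nondecreasing in $u$. By
Blichfeldt's principle, for any $\beta_i>0$,
\begin{equation}\label{blich}
\#\{\alpha\in\oo\mid |\sigma_i\alpha |<\beta_i\text{ for all }i\}
\geq e^{-Nd}\prod\beta_i.
\end{equation}
Since $L$ represents $1$, this gives $h(u)\geq u-N$.

For $z\geq 0$, a ball of radius $e^{y_i+z_i}$ in
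$L\otimes_{\sigma_i}\RR$ is covered by at most $(5e^{z_i})^r$ balls of
diameter $e^{y_i}$. Hence
\begin{equation}\label{pack}
H(y+z)\leq H(y)+r\bar z+r\log 5.
\end{equation}
Put $C_1=r+r\log 5+\log 2$ and $S(x)=\{ i\mid |x_i|>e^{y_i}\}$. We have:

\medskip

(*) If $H(y+z)>H(y)+C_1$, then some $x\in\BB (y+z)$ has
$\sum_{i\in S(x)}z_i>d$.

\medskip

\noindent Otherwise $\BB (y+z)$ is covered by at most $2^d$ sets
$\BB (y+z')$ with $z'\geq 0$ and $\bar z'\leq 1$, contrary to
\eqref{pack}.

Fix $0<\e<1$. Call $u\in [0,3N]$ a jump if $h(u+\e^2N)>h(u)+C_1$. Let
$u$ be a jump and choose $y$ with $\bar y=u$ and $H(y)=h(u)$. For
$\beta\in\oo^+$ define $\rho (\beta )\in\RR^d$ by
$\rho (\beta )_i=\max\{ 0,y_i-\frac 12\log\sigma_i\beta\}$. There is a
nonzero $x_0\in\BB (y+\e^2N)$. Since $\beta_0=Q(x_0)$ has norm at
least $1$, the mean of $\rho (\beta_0)$ is at most $u+\e^2N\leq 4N$.

Start with $\beta =\beta_0$. As long as the mean of $\rho (\beta )$ is
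at least $\e N$, statement (*) applies to $z=\e\rho (\beta )$, and we
replace $\beta$ by $\beta +Q(x)$. This makes $\rho (\beta )$ vanish on
$S(x)$, so its mean drops by more than $1$. After at most $4N$ steps
we reach an element $\beta$ of norm at least $e^{2(u-\e N)d}$ such
that, for all $i$,
$$\tfrac 12\log\sigma_i\beta\leq y_i+\e^2N+\e\rho (\beta_0)_i+O(\log N).$$
If $|\sigma_i\alpha |<\sigma_i\beta$ for all $i$, then $\beta +\alpha$
is totally positive, so it is represented by $L$. From \eqref{blich}
and \eqref{pack} we get $h(u)\geq 2u-N-O(\e N)$.

Now let $u\in [0,N]$ be arbitrary and put $u_j=u+j\e^2N$. If $u_j$ is
the first jump in this progression, then
$h(u)\geq h(u_j)-jC_1\geq 2u-N-O(\e N)$. If there is no jump, then
$h(u)\geq h(3N)-O(\e^{-2})\geq 2N-O(\e^{-2})$. As $\e$ is arbitrary,
we are done.
\end{proof}

\begin{lemma}
Assume that $N\to\infty$. Let $K$ be a classical lattice of rank at
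most $r$ and let $P$ be an orthogonal projection of
$K\otimes_{\sigma_i}\RR$. Put
$\phi (\xi )=\EE\cos (2\pi e^{-y_i}\xi\cdot X_i)$, where $X$ is the
Gaussian on $(K,y+N^2e_i)$. Suppose that $\phi (\xi )\leq e^{-N^3}$
whenever $|\xi |\leq N^2$ and $|P\xi |\geq 1/N$. Then
$\lambda_i(K,y)\geq\rank P-O(N^{-2})$.
\end{lemma}
\begin{proof}
The Gaussian on $(K,y)$ is obtained from $X$ by inserting the weight
$\exp (-\pi b|e^{-y_i}X_i|^2)$, where $b=1-e^{-2N^2}$. By Fourier
inversion, its component $Y_i$ satisfies
$$\rank P-2\pi b\,\EE |PY_i|^2=\frac{2\pi}b\cdot
\frac{\int |P\xi |^2e^{-\pi |\xi |^2/b}\phi (\xi )\, d\xi}
{\int e^{-\pi |\xi |^2/b}\phi (\xi )\, d\xi}.$$
The denominator is $\gg\theta (K,y)/\theta (K,y+N^2e_i)\geq e^{-rN^2}$.
The region $|P\xi |<1/N$ contributes at most $N^{-2}$ to the quotient
of integrals, and its complement contributes $O(e^{-N^3})$ to the
numerator.
\end{proof}

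Next we produce a unary lattice with many vectors in a small box. Note
that exterior powers and tensor products of classical lattices are
classical.

\begin{lemma}
Assume that $N\to\infty$ and fix $0<\e<\frac 14$. Then there are a
classical unary lattice $J$, a set $\mathcal A\subseteq J$ with
$\#\mathcal A\geq e^{\e Nd/r}$, and $v\in\RR^d$ with
$0\leq\bar v\leq 6r\e N$, such that $|z_i|\leq e^{v_i}$ for all
$z\in\mathcal A-\mathcal A$ and all $i$.
\end{lemma}
\begin{proof}
Let $I=[(\frac 12+\e )N,(\frac 12+2\e )N]$. For $0\leq s\leq 3N$ let
$n_i(y,s)$ be the number of eigenvalues $\geq N^{14}e^{-2s}$ of the
matrix $C_i$ of $(L_y,y)$. Put $y^*=y+(s-4\log N)e_i$. We claim that
\begin{equation}\label{act}
\lambda_i(L_y,y+s)\geq n_i(y^*,s)-o(1)\qquad\text{if }W(y^*)=W(y).
\end{equation}
Let $Y_i$ and $C_i$ belong to $(L_y,y^*)$ and let $P$ be the projection
onto the eigenspaces counted by $n_i(y^*,s)$. Let $\phi$ be the
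function of Lemma 2.3 for $(L_y,y+s)$. By Lemma 1.1(iii), $\phi (\xi )$
is at most the $\lfloor e^{2s}\rfloor$-th power of
$\EE\cos (2\pi N^{-4}\xi\cdot Y_i)$. We have $1-\cos 2\pi t\geq 8t^2$
for $|t|\leq\frac 12$ and, by \S1.2(1), the event $|Y_i|>N^2/2$
contributes $O(e^{-N^4/8})$ to $C_i$. So for $|\xi |\leq N^2$ and
$|P\xi |\geq 1/N$ we get
$$1-\EE\cos (2\pi N^{-4}\xi\cdot Y_i)\gg N^4e^{-2s}.$$
Thus Lemma 2.3 applies and gives \eqref{act}.

We average \eqref{act} over $y\in T\times I$. The condition
$W(y^*)=W(y)$ fails with probability $o(1)$, by Lemma 1.2(i), and the
law of $y^*$ differs from that of $y$ by $o(1)$ in total variation. We
then average over $i$ and integrate over $s$. The result is
$$\EE_I\, g(L_y,y+3N)\geq\EE_I(3mN-D(y))-o(N).$$
On the other hand, $g(L_y,y+3N)\leq m(\bar y+2N)+1/d$, by \S1.2(2) and
Lemma 1.2(iv). Hence $\EE_I(m\bar y-D(y))\leq\EE_I\, m(2\bar y-N)+o(N)$.
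So we can fix $y\in T\times I$ with
$$m\bar y-D(y)\leq 5r\e N.$$
By Lemmas 2.2 and 1.2(ii), $\theta :=\theta (L_y,y)\geq
e^{(2\e -o(1))Nd}$. In particular, $m\geq 1$.

Let $J=\bigwedge^mL_y$. Take independent Gaussians
$X^{(0)},\ldots,X^{(m)}$ on $(L_y,y)$ and let $Z^{(k)}\in J$ be the
exterior product of all but $X^{(k)}$. For a suitable $A=O(1)$, with
probability at least $\frac 12$ we have $Z^{(0)}\neq 0$ and all
$Z^{(k)}$ satisfy \eqref{det}. Fix $X^{(1)},\ldots,X^{(m)}$ so that
this event has conditional probability at least $\frac 12$. Every
value of $X^{(0)}$ has probability at most $1/\theta$, so at least
$\theta /2$ values occur in the event. By Cramer's rule, $X^{(0)}$ is
determined by $Z^{(1)},\ldots,Z^{(m)}$. Hence at least
$(\theta /2)^{1/m}-1$ nonzero vectors $Z\in J$ satisfy \eqref{det}.

For such a $Z$ put $p_i=\lceil\log |Z_i|-my_i\rceil$. The positive
$p_i$ have sum $O(d)$ and $\sum p_i\geq -m\bar yd$, so
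$\sum |p_i|=O(Nd)$. This leaves $e^{O(d\log N)}$ possibilities for
$p\in\ZZ^d$. We take for $\mathcal A$ the set of the $Z$ with the most
frequent $p$, and we put $v=my+p+\log 2$.
\end{proof}

\begin{lemma}
The root discriminant $\delta$ is bounded along our sequence.
\end{lemma}
\begin{proof}
Otherwise we may assume that $N\to\infty$. We choose a large number
$M$, then a small $\eta>0$. We put $k=\lceil (M+2)/\eta\rceil$ and
choose $\e>0$ so that $k\e$ is small. These choices will depend only
on $r$. Let $J,\mathcal A,v$ be as in Lemma 2.4.

{\em Multipliers.} Fix $i$ and divide $\RR$ into half-open intervals
$[j\eta N,(j+1)\eta N)$. Suppose that $q$ of them contain a number
$\log |z_i|$ with $0\neq z\in\mathcal A-\mathcal A$. Then
$\#\mathcal A\leq\lceil e^{\eta N}\rceil^q$. Indeed, if the highest of
these intervals begins at $\log t$, then the image of $\mathcal A$ in
$J\otimes_{\sigma_i}\RR$ can be cut into $\lceil e^{\eta N}\rceil$
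pieces of diameter less than $t$, and we use induction on $q$. So
$q\geq\e d/(2r\eta )$. Since $\prod_j|z_j|\geq 1$, all the numbers
$\log |z_i|$ lie in $[v_i-6r\e Nd,v_i]$. Comparing the two estimates,
we find two occupied intervals whose indices differ by at least $2$
and at most $24r^2$. So there are nonzero
$z,z'\in\mathcal A-\mathcal A$ such that
$$\eta N\leq b_i:=\log |z_i|-\log |z'_i|\leq\kappa N,\qquad
\text{where }\kappa =25r^2\eta.$$
For $0\leq j\leq k$ put
$z^{(j)}=z^{\otimes (k-j)}\otimes z'^{\otimes j}\in J^{\otimes k}$.
Then $|z^{(j)}_l|\leq e^{kv_l}$ for all $l$, and
$$|z^{(j)}_i|=e^{kv_i-t_i-jb_i},\qquad\text{with }0\leq t_i\leq
6kr\e Nd.$$

{\em Good indices.} Call $i$ good at $y$ if the Gaussian on $(L_y,y)$
satisfies
$$\PP\big( e^{-(M-1)N}\leq |\omega\cdot Y_i|\leq N\big)\geq 1/(4r)$$
for every unit vector $\omega$ of $L_y\otimes_{\sigma_i}\RR$. Let $Z$
be as in Lemma 1.2(iii) and put $\zeta_i=\log |Z_i|-my_i$. If $i$ is
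not good, then with probability at least $\frac 12$ we have $Z\neq 0$
and $\zeta_i\leq -(M-2)N$. But $\sum\zeta_i\geq -m\bar yd$ when
$Z\neq 0$, and the sum of the positive $\zeta_i$ has mean $O(d)$. So
if $0\leq\bar y\leq N$, all but $O(d/M)$ indices are good at $y$.

{\em The contradiction.} Let $I=[0.6N,0.7N]$. By Lemmas 2.2 and
1.2(ii), $m(y)\geq 1$ on $T\times I$. Put
$K_y=J^{\otimes k}\otimes L_y$. For $2\kappa N\leq s\leq 3N$ let
$y^*=y+(t_i+s+MN)e_i$. We claim that
\begin{equation}\label{sat}
\lambda_i(K_y,y+kv+s)\geq m-o(1)\qquad\text{if $W(y^*)=W(y)$ and $i$
is good at $y^*$}.
\end{equation}
Let $\phi$ be the function of Lemma 2.3 for $(K_y,y+kv+s)$ and let $X$
be the Gaussian on $(L_y,y^*)$. We apply Lemma 1.1(iii) to
$n=\lfloor e^{2s}/(k+1)\rfloor$ copies of each $z^{(j)}\otimes X$ and
get
$$\phi (\xi )\leq\prod_{j=0}^k
\big(\EE\cos (2\pi e^{MN-jb_i}\xi\cdot Y_i)\big)^n.$$
Let $1/N\leq |\xi |\leq N^2$. With probability at least $1/(4r)$, the
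number $e^{MN-jb_i}|\xi\cdot Y_i|$ is $>\frac 12$ for $j=0$ and
$<\frac 12$ for $j=k$. So for some $j$ it lies in
$[\frac 12e^{-\kappa N},\frac 12]$ with probability at least
$1/(4r(k+1))$. The corresponding factor is at most
$\exp (-ce^{2\kappa N})$, with $c=c(r,k)>0$. Now \eqref{sat} follows
from Lemma 2.3, with $P$ the identity.

By Lemma 1.2(i), $\PP_I(W(y^*)\neq W(y))=O(k\e )+o(1)$. The point
$y^*$ is uniform in $T\times I'$ for a translate $I'\subseteq [0,N]$
of $I$. So the probability that $i$ is not good at $y^*$ is at most
$10\,\PP_{[0,N]}(i\text{ is not good})$, which has mean $O(1/M)$ over
$i$. Averaging \eqref{sat} and integrating over $s$, we get
$$\EE_I\, g(K_y,y+kv+3N)\geq 3N\,\EE_Im-O(M^{-1}+\eta +k\e )N.$$
By Lemma 1.2(iv), \S1.2(2) applies to $K_y$ with
$h=\bar y+k\bar v+O(1)$. It bounds the left side by
$(2.7+6kr\e )N\,\EE_Im+1/d$. Since $\EE_Im\geq 1$, this is a
contradiction when $M^{-1}$, $\eta$ and $k\e$ are small enough.
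\end{proof}

From now on we assume, after passing to a subsequence, that
$\delta\to\delta_\infty<\infty$. Constants may depend on
$\delta_\infty$. We put
$$u_0=N-\log\tfrac 32,\qquad\text{so that }e^{2u_0}=\tfrac 49\delta.$$

\begin{lemma}
There is $c>0$ such that $g(L,\tau +u_0)\geq c$ for all $\tau\in T$
outside a set of measure $o(1)$.
\end{lemma}
\begin{proof}
For a fixed $s>0$ put $s_i=se^{2\tau_i}$ and
$$G(a,b)=\sum_{\alpha\in\oo^+}\prod_i(\sigma_i\alpha /s_i)^{a-1}
e^{-b\sigma_i\alpha /s_i}.$$
As $L$ is universal, $\theta (L,\tau +u_0)\geq G(1,b_*)$, where
$b_*=9\pi s/(4\delta )$. For $a>1$, Poisson summation gives
$$G(a,b)=\Big(\frac{s\Gamma (a)}{b^a\sqrt\delta}\Big)^d(1+\Psi ),\qquad
|\Psi |\leq\sum_{0\neq\xi\in\dd^{-1}}\prod_iw(2\pi s_i\sigma_i\xi /b),$$
where $w(x)=(1+x^2)^{-a/2}$.

We integrate this bound over $T$, noting that $2\tau$ is also uniform
in $T$. The generators of a given ideal $\xi\oo$ contribute
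$\frac 2R\int\prod w(e^{t_i})\, dt_1\cdots dt_{d-1}$, where the
integral is over the hyperplane
$e^{\sum t_i}=(2\pi s/b)^d|{\rm N}_{F/\QQ}\xi |$. For $1<\sigma<a$ put
$M(\sigma )=\int_0^\infty w(x)x^{\sigma -1}dx$. We multiply and divide
the integrand by $e^{\sigma\sum t_i}$, and we bound the factor
$w(e^{t_d})e^{\sigma t_d}$ by $1$. Summing over the ideals, we obtain
$$\int_T|\Psi |\leq\frac 2R\, M(\sigma )^{d-1}
\Big(\frac{b\delta}{2\pi s}\Big)^{\sigma d}\zeta_F(\sigma ).$$
Suppose that $a,\sigma,s$ satisfy
\begin{equation}\label{cond}
M(\sigma )\Big(\frac{\delta_\infty}{2\pi s}\Big)^\sigma
\limsup\zeta_F(\sigma )^{1/d}<3.562.
\end{equation}
Then, by \S1.4(2), $\Psi\to 0$ in measure at $(a,1)$ and at every
fixed point close to it. The function $\log G$ is convex. We apply this
to three points: $(a,1)$, a nearby point of the segment from $(a,1)$ to
$(1,\lim b_*)$, and the end of this segment. Letting the nearby point
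approach $(a,1)$, and using that $G$ decreases in $b$, we find that
outside a set of measure $o(1)$
\begin{equation}\label{tan}
\frac 1d\log G(1,b_*)\geq\log\frac s{\sqrt{\delta_\infty}}+h(a)
-\frac{9\pi as}{4\delta_\infty}-o(1),
\end{equation}
where $h(a)=a+\log\Gamma (a)+(1-a)\psi (a)$. We have
$h(\frac 32)>1.3609$ and $h(3)>1.8475$. Put
$z=(\delta_\infty /\delta_0)^{1/2}\geq 1$.

If $z\leq 2$, take $a=\frac 32$ and $s=0.118z\delta_\infty$. As
$\sigma\to 1$, $M(\sigma )$ tends to
$\Gamma (\frac 12)\Gamma (\frac 14)/(2\Gamma (\frac 34))<2.6221$, and
$2.6221/(2\pi\cdot 0.118)<3.54$. So, by \S1.4(3), \eqref{cond} holds
for $\sigma$ close to $1$. The main term in \eqref{tan} exceeds
$1.277+2\log z-1.252z$. This is concave in $z$ and positive at $z=1$
and $z=2$.

If $z>2$, take $a=3$, $\sigma =2$ and $s=0.109\delta_\infty$. We have
$M(2)=1$, $\zeta_F(2)^{1/d}\leq\zeta (2)$ and
$\zeta (2)/(2\pi\cdot 0.109)^2<3.51$, so \eqref{cond} holds. The main
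term in \eqref{tan} exceeds $\frac 12\log\delta_\infty -0.369-2.312$,
which is positive because $\delta_\infty>243$.
\end{proof}

It remains to show that no classical lattices of bounded rank can
satisfy the conclusion of Lemma 2.6. Universality will not be used
again.

The next lemma says that a monotone periodic function hardly depends
on the one variable in which it is not assumed to be monotone. The use
of monotonicity together with equal influences, \S1.2(4), follows the
sharp threshold arguments of [FK] and [K+]. The random subset in the
proof is a device of Katz and Trevisan [KT].

\begin{lemma}
For $1\leq i\leq d$ let $\Phi_i:\RR^d/\Gamma\to [0,1]$ be measurable
and nonincreasing in every $y_j$ with $j\neq i$. Suppose that for each
bounded interval $I$ we have
$\EE_I|\Phi_i(y+te_i)-\Phi_i(y)|=O_I(|t|)$. Then, for fixed $I$ and $t$,
$$\frac 1d\sum_i\EE_I|\Phi_i(y+te_i)-\Phi_i(y)|\to 0.$$
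\end{lemma}
\begin{proof}
Multiply $\Phi_i$ by a fixed Lipschitz function of $\bar y$ with
compact support, equal to $1$ near $I$. Let $\nu_i$ be the spectral
measure of the product, i.e. the measure whose density is the squared
modulus of its Fourier transform. It has mass $O(1)$ and lives on the
dual group $\{ w\in\RR^d\mid w\cdot\Gamma\subseteq\ZZ\}$. By
Plancherel's theorem, $\int\sin^2(\pi tw_j)\, d\nu_i$ is $O(|t|/d)$
for $j\neq i$, by \S1.2(4), and $O(|t|)$ for $j=i$. Averaging over
$t\in [0,1/\eta ]$ we get, for every $\eta>0$,
\begin{equation}\label{spec}
\int\min\{\eta^2,w_j^2\}\, d\nu_i=O(\eta /d)\quad (j\neq i),\qquad
\nu_i(|w_i|>\eta )=O(1/\eta ).
\end{equation}
We must show that $\frac 1d\sum_i\int\sin^2(\pi tw_i)\, d\nu_i\to 0$.
If this fails, then there is $a>0$ such that, along a subsequence, at
least $ad$ indices $i$ satisfy $\nu_i(a\leq |w_i|\leq 1/a)\geq a$.

Fix a small $\eta>0$. In the rest of the proof the constants may
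depend on $a$, but not on $\eta$. For each of our $ad$ indices $i$, by
\eqref{spec} and Markov's inequality, the vectors $w$ with
\begin{equation}\label{sparse}
a\leq |w_i|\leq 1/a,\qquad\max_{j\neq i}|w_j|=O(1),\qquad
\sum_{j\neq i}\min\{\eta^2,w_j^2\} =O(\eta )
\end{equation}
form a set of $\nu_i$-measure at least $a/2$. Call
$\{ j\neq i\mid |w_j|>\eta\}$ the head of $w$. It has $O(1/\eta )$
elements, and the vectors whose head contains a given $j$ have measure
$O(1/(\eta d))$. So we can choose successively a list of vectors
satisfying \eqref{sparse}, with pairwise disjoint heads, whose length
tends to infinity with $d$.

By \S1.4(1) there is a constant $S\geq 1$ with $S^d\geq 4^dR$. Choose
$p=p(\eta )\in (0,1)$ with $(\eta /S)^{2p}\geq\frac 12$. A random set
containing each index independently with probability $p$ contains one
of the heads in our list with probability $1-o(1)$. Hence there is a
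set $P$ of at most $2pd$ indices with the following property: for at
least $ad/2$ indices $i$, some $w$ satisfies \eqref{sparse} and has its
head in $P$. Call these indices marked.

Put $s_j=\eta$ for $j\in P$ and $s_j=S$ otherwise. Let $v$ be the
Gaussian on $(\Gamma,\sum v_j^2/s_j^2)$. The lattice $\Gamma$ has
covolume $\sqrt d\, R$ in its hyperplane. So, by Poisson summation, the
total mass is at least $\prod s_j/(R(\sum s_j^2)^{1/2})\geq
2^d/(S\sqrt d)$. Thus $\PP (v=0)\to 0$. We now compare $v$ with the
continuous Gaussian, as in \S1.1. We get
$\EE (\sum c_jv_j)^2\leq\sum c_j^2s_j^2$ for all real $c_j$. Using the
function $\max\{ 0,1-3|v_i|/a\}$, which is of positive type, we also
get $\PP (|v_i|\leq a/3)\gg 1$.

Let $i$ be marked, with vector $w$, and put
$\rho =\sum_{j\neq i}w_jv_j$. Then $\EE\rho^2=O(\eta )$. So, for small
$\eta$, with probability $\gg 1$ we have both $|v_i|\leq a/3$ and
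$|\rho |\leq\eta^{1/4}$. In this case the integer $w_iv_i+\rho$ has
absolute value less than $1$. Hence it vanishes, and
$|v_i|\leq\eta^{1/4}/a$. We conclude that the number $n(v)$ of indices
$i$ with $|v_i|\leq\eta^{1/4}/a$ satisfies $\EE\, n(v)\gg d$.

If $v\neq 0$ comes from the unit $\e$, then $\e^2-1$ is a nonzero
integer, so
$$0\leq\sum_i\log |e^{2v_i}-1|\leq 2\sum_i|v_i|+n(v)\log (4\eta^{1/4}/a).$$
As $\EE |v_i|\leq S$, this gives
$\EE\, n(v)\leq 2Sd/\log (a/(4\eta^{1/4}))+o(d)$. For small $\eta$ we
have a contradiction.
\end{proof}

We now look at a single place. Let $K$ be a classical lattice of rank
$m\geq 1$, let $y\in\RR^d$ and fix $i$. For $b>0$ let $\mu^b$ be the
measure on $\RR^m$ which, for each $x\in K$, gives to the point
$e^{-y_i}x_i$ a mass proportional to
$$\exp\Big(-\pi b\sum_{j\neq i}|x_j|^2e^{-2y_j}\Big).$$
We normalize it by $\int e^{-\pi |x|^2}d\mu^b=1$. By \S1.2(1), the
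ball of radius $t\geq 1$ about $0$ has measure $O(t^m)$. So any
sequence of such measures has a subsequence that converges against all
rapidly decreasing continuous functions. This is the sense in which we
take limits, and the inequalities of Lemma 1.1 pass to them.

A measure $\mu$ is {\em homogeneous of degree $l$} if
$\mu (tS)=t^l\mu (S)$ for all $t>0$ and all Borel sets $S$. The
following lemma is what makes our constants independent of the rank.

\begin{lemma}
Let $b_1,b_2>0$, $b_0=b_1+b_2$ and $b_3=b_1b_2/(b_1+b_2)$. Suppose
that, along a sequence of triples $(K,y,i)$ with $m$ fixed,
$\mu^{b_k}$ converges to a homogeneous measure $\mu_k$ of degree
$l_k$, for $0\leq k\leq 3$. If $\mu_0$ is not supported on a
hyperplane, then
$$l_1+l_2\geq m+l_0\qquad\text{and}\qquad l_3=m.$$
\end{lemma}
\begin{proof}
Write $\ee (t)=e^{2\pi\sqrt{-1}t}$ and $l=l_1+l_2$. In this proof the
constants may depend on the measures $\mu_k$. For $k=1,2$ put
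$$A_k(a,\xi )=\int e^{-\pi |x-a|^2}\ee (\xi\cdot x)\, d\mu_k(x),\qquad
f_k(a)=A_k(a,0),\qquad f^*_k(\xi )=A_k(0,\xi ).$$
By \S1.1, $f_k$ and $f^*_k$ take values in $[0,1]$. By Lemma 1.1(ii),
\begin{equation}\label{coset}
|A_k(a,\xi )|\leq f_k(a)f^*_k(\xi ).
\end{equation}

{\em Step 1.} We use homogeneity to improve \eqref{coset} to
\begin{equation}\label{loc}
|A_k(a,\xi )|\ll\Omega (a,\xi )f_k(a/2)f^*_k(\xi /2),\qquad
\Omega (a,\xi )=\min\Big\{ 1,\frac{1+|a|+|\xi |}{|a\cdot\xi |}\Big\}.
\end{equation}
Let $h(x)=e^{-\pi |x-a|^2}\ee (\xi\cdot x)$ and $z=x-a$. If $q$ is a
fixed polynomial, the inversion formula for the Fourier transform with
a Gaussian window gives
$$q(z)e^{-\pi |z|^2}=\iint c(a',\xi')e^{-\pi |z-a'|^2}\ee (\xi'\cdot z)
\, da'd\xi'.$$
Here $|c|$ is the modulus of a polynomial times
$e^{-\pi (|a'|^2+|\xi'|^2)/2}$. So $|c|\ll G(a')G(\xi')$, where
$G(x)=e^{-\pi |x|^2/3}$, and \eqref{coset} gives
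$|\int q(z)h\, d\mu_k|\ll (f_k*G)(a)\, (f^*_k*G)(\xi )$. Up to constant
factors, the two convolutions are $\int e^{-\pi |x-a|^2/4}d\mu_k$ and
$\int e^{-4\pi |x|^2}\ee (\xi\cdot x)\, d\mu_k$. By homogeneity, we get
$$\Big|\int q(z)h\, d\mu_k\Big|\ll f_k(a/2)f^*_k(\xi /2).$$
Homogeneity also gives $\int (x\cdot\nabla h+l_kh)\, d\mu_k=0$, that is,
$$\sqrt{-1}\, (a\cdot\xi )A_k(a,\xi )=\int\Big( a\cdot z+|z|^2
-\sqrt{-1}\,\xi\cdot z-\frac{l_k}{2\pi}\Big) h\, d\mu_k.$$
The last estimate, for the monomials $q$ of degree at most $2$, now
yields \eqref{loc}.

{\em Step 2.} Put
$$H(s,t)=\iint\exp\big( -\pi |x+x'|^2/s^2-\pi |x-x'|^2/t^2\big)\,
d\mu_1(x)\, d\mu_2(x').$$
This function is increasing in $s$ and in $t$ and is homogeneous of
degree $l$. So changing $s$ or $t$ by a bounded factor changes it by a
bounded factor. For $M\geq 1$ let $J(M)=H(M,1)$ and
$J^*(M)=M^{m-l}J(M)$. Evaluating the Gaussian integrals in $a$ and
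$\xi$, we find
\begin{align}
\int f_1(a)f_2(a)e^{-\pi |a|^2/M^2}da&\asymp H(M,1)=J(M),\label{Ja}\\
\int f^*_1(\xi )f^*_2(\xi )e^{-\pi |\xi |^2/M^2}d\xi&\asymp
M^mH(1,1/M)=J^*(M),\label{Jx}\\
\iint A_1\overline{A_2}\, e^{-\pi (|a|^2+|\xi |^2)/(4M^2)}da\, d\xi
&\asymp M^mH(M,1/M)=M^{m-l}J(M^2).\nonumber
\end{align}
From now on let $a$ and $\xi$ be independent random vectors, with
densities proportional to the integrands of \eqref{Ja} and \eqref{Jx}.
By \eqref{loc},
\begin{equation}\label{rec}
J(M^2)\ll J(M)^2\,\EE\,\Omega (a,\xi ).
\end{equation}

{\em Step 3.} We show that there is $p>0$ such that, for all $M\geq 1$,
all $0<t\leq 1$ and all unit vectors $\omega$,
\begin{equation}\label{slab}
\PP (|a\cdot\omega |\leq tM)\ll t^p.
\end{equation}
Let $p$ be the least value of
$2\pi\int (x\cdot\omega )^2e^{-\pi |x|^2}d\mu_0$. It is positive by our
hypothesis on $\mu_0$. Put
$q_t(x)=|x|^2+(t^{-2}-1)(x\cdot\omega )^2$ and
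$\Theta (t)=\int e^{-\pi q_t}d\mu_0$. Then $t\Theta'(t)/\Theta (t)$ is
the mean of $2\pi (x\cdot\omega )^2/t^2$ for the weight $e^{-\pi q_t}$.
By Lemma 1.1(i), this mean can only decrease when $q_t$ is replaced by
the larger form $|x|^2/t^2$. After the replacement it is at least $p$,
by homogeneity. Hence $\Theta (t)\leq t^p$.

By the definition of $f_1$ and $f_2$, the vector $a$ is the sum of
$(x+x')/(2+M^{-2})$ and an independent centred normal vector, where
$(x,x')$ is distributed by $\mu_1\otimes\mu_2$ with a Gaussian weight.
Before passing to the limit, $(x,x')$ is the $i$-th component of a
Gaussian on $K\times K$. We apply Lemma 1.1(i) to the diagonal of
$K\times K$ and to the function $\exp (-\pi (a\cdot\omega )^2/(tM)^2)$.
Omitting the normal vector only increases the mean of this function.
Since $b_1+b_2=b_0$, on the diagonal $x=x'$ is distributed by $\mu_0$
with the weight $\exp (-\pi |x|^2/(M^2+\frac 12))$. By homogeneity and
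$\Theta (t)\leq t^p$, the resulting mean is $O(t^p)$. This proves
\eqref{slab}.

{\em Step 4.} We show that there is no $\kappa>0$ with
$J^*(M)\gg M^\kappa$ for all $M$. Suppose that there is one, and put
$\kappa'=\kappa /(2m)$. Since $f_k,f^*_k\leq 1$, each of the
inequalities
$$|a|\leq M\log M,\qquad |\xi |\leq M\log M,\qquad
|\xi |\geq M^{\kappa'}$$
fails with probability $O(M^{-c})$ for some $c>0$. By \eqref{slab}, the
same is true of $|a\cdot\xi |\geq M^{1-\kappa'/2}|\xi |$. When all four
hold, $\Omega (a,\xi )\ll M^{-\kappa'/2}\log M$. So \eqref{rec} gives
$J(M^2)\leq J(M)^2M^{-c'}$ for some $c'>0$ and all large $M$. Thus
$\log J(M)/\log M$ drops by at least $c'/2$ each time $M$ is squared.
This contradicts $J(M)\geq J(1)>0$.

{\em Step 5.} The ratio $H(1,1)/H(M,1)$ is the mean of
$\exp (-\pi (1-M^{-2})|x+x'|^2)$ for the weight defining $H(M,1)$. By
Lemma 1.1(i), it is at most the corresponding mean on the diagonal,
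which is $M^{-l_0}$. So $J^*(M)\gg M^{m-l+l_0}$, and Step 4 gives
$l\geq m+l_0$.

Since $b_3^{-1}=b_1^{-1}+b_2^{-1}$, Lemma 1.1(iii) gives
$f^*_1(\xi )f^*_2(\xi )\gg\int e^{-\pi |x|^2/2}\ee (\xi\cdot x)\, d\mu_3$.
We insert this in \eqref{Jx} and get $J^*(M)\gg M^{m-l_3}$. By Step 4,
$l_3\geq m$. The opposite inequality holds because the ball of radius
$t\geq 1$ has measure $O(t^m)$.
\end{proof}

Let $I=[u_0,u_0+10^{-3}]$. By Lemmas 2.6 and 1.2(ii), and since $g$ is
increasing, we have $\EE_Im\geq 1-o(1)$. For $0<b\leq 1$ define
$$\ell (b)=\frac{\EE_I\big( m-\bar\lambda (L_y,y-\frac 12\log b)\big)}
{\EE_Im}\in [0,1].$$

\begin{lemma}
For fixed $b_1,b_2>0$ with $b_1+b_2\leq 1$ we have
$\ell (b_1)+\ell (b_2)\leq\ell (b_1+b_2)+o(1)$. For fixed
$b\leq\frac 14$ we have $\ell (b)=o(1)$.
\end{lemma}
\begin{proof}
Let $b_0,b_3$ be as in Lemma 2.8. For $0\leq k\leq 3$ put
$s_k=-\frac 12\log b_k$ and $\lambda^{(k)}=\lambda_i(L_y,y+s_k)$. Take
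$(y,i)$ uniform in $T\times I\times\{ 1,\ldots,d\}$. We show that for
every $\eta>0$, with probability $1-o(1)$,
\begin{equation}\label{goal}
\lambda^{(1)}+\lambda^{(2)}\geq m+\lambda^{(0)}-\eta\qquad\text{and}
\qquad\lambda^{(3)}\geq m-\eta.
\end{equation}
This implies the first claim and, on taking $b_1=b_2=2b$, the second.

Fix an orthonormal basis of each $L\otimes_{\sigma_i}\RR$. For a fixed
coordinate vector $\xi$ and a fixed $k$ let
$\Phi_i(y)=\EE\cos (\xi\cdot Y_i)$, where $Y_i$ belongs to
$(L_y,y+s_k)$. This function is periodic. By Lemmas 1.1(i) and 1.2(i),
it is nonincreasing in $y_j$ for $j\neq i$. If the lattice is kept
fixed, its derivative in $y_i$ is bounded, by \S1.2(1), and the changes
of $W(y)$ are controlled by Lemma 1.2(i). So Lemma 2.7 applies, on a
fixed interval containing $I$. Thus, for fixed $t$ and $\xi$, we have
$\Phi_i(y+te_i)-\Phi_i(y)\to 0$ in probability. Also $W(y+te_i)=W(y)$
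with probability $1-o(1)$. Finally, $D(y)=O(1)$ by Lemma 1.2(iv). So,
outside a set of arbitrarily small probability, the matrix $C_i$ of
$(L_y,y)$ has its determinant bounded away from $0$.

Suppose that \eqref{goal} fails with probability bounded away from $0$
along a subsequence. By a diagonal argument, we can choose pairs
$(y,i)$ violating \eqref{goal} such that $\det C_i\gg 1$ and such that,
for all $k$ and all rational $t$ and $\xi$, we have
$\Phi_i(y+te_i)-\Phi_i(y)\to 0$ and eventually $W(y+te_i)=W(y)$. Here
$m\geq 1$, since \eqref{goal} is trivial for $m=0$. After passing to a
subsequence, $m$ is constant and the measures $\mu^{b_k}$ of
$(L_y,y,i)$ converge to measures $\mu_k$.

The law of $Y_i$ for $(L_y,y+s_k+te_i)$ tends to a multiple of
$e^{-\pi |x|^2}d\mu_k(e^{s_k+t}x)$. The characteristic functions of
these laws are equicontinuous, so by our choice the limit is the same
for all rational $t$. Hence all dilates of $\mu_k$ are proportional,
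i.e. $\mu_k$ is homogeneous. Its degree is
$2\pi\int |x|^2e^{-\pi |x|^2}d\mu_k=\lim\lambda^{(k)}$. Since
$b_0\leq 1$, Lemma 1.1(i) and $\det C_i\gg 1$ show that $\mu_0$ is not
supported on a hyperplane. Now Lemma 2.8 contradicts the failure of
\eqref{goal}.
\end{proof}

\begin{proof}[{\bf Proof of Theorem 2.1}]
Let $S$ be a large constant. By \S1.2(1),
$$\EE_I\, g(L_y,y+S)\geq\Big( S-\frac 12\int_{e^{-2S}}^1\ell (b)
\frac{db}b\Big)\,\EE_Im.$$
By \S1.2(2) and Lemma 1.2(iv), the left side is at most
$(u_0+10^{-3}+S-N)\,\EE_Im+1/d$. Therefore
\begin{equation}\label{low}
\liminf\int_{e^{-2S}}^1\ell (b)\frac{db}b\geq\log\frac 94-0.002>0.8089.
\end{equation}

On the other hand, Lemma 2.9 and $\ell\leq 1$ give the following, up to
$o(1)$. We have $\ell (b)=0$ for $b\leq\frac 14$, $\ell (b)\leq\frac 13$
for $b\leq\frac 13$, $\ell (b)\leq\frac 12$ for $b\leq\frac 12$, and
$\ell (1-b)\leq 1-\ell (b)$. For $\frac 14\leq b\leq\frac 12$ we pair
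$b$ with $1-b$, and we note that $t/b+(1-t)/(1-b)$ is nondecreasing in
$t$. By bounded convergence, the upper limit of the integral in
\eqref{low} is at most
\begin{multline*}
\int_{1/4}^{1/3}\Big(\frac 1{3b}+\frac 2{3(1-b)}\Big) db
+\int_{1/3}^{1/2}\Big(\frac 1{2b}+\frac 1{2(1-b)}\Big) db
+\int_{3/4}^1\frac{db}b\\
=\frac 43\log\frac 43+\frac 23\log\frac 98+\frac 12\log 2<0.8087.
\end{multline*}
This contradicts \eqref{low}. So our sequence of fields does not exist.
\end{proof}

\section{Some remarks on non-classical lattices}

The lattices of [Be] and [XZ] are only required to be integral. For
these our method gives a weaker conclusion, in which the bound on the
root discriminant is still independent of the rank.

\begin{theorem}
For every $r$ there is a number $d'(r)$ with the following property. If
a totally real field of degree greater than $d'(r)$ has a universal
integral lattice of rank at most $r$, then its root discriminant is
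less than $22000$.
\end{theorem}
\begin{proof}
Take a sequence of counterexamples with $d\to\infty$. Scaling by $2$,
we get classical lattices $L$ that represent all of $2\oo^+$. In \S2
universality was used only in the proofs of Lemmas 2.2 and 2.6. In the
first of these we represent $2$ and $2(\beta +\alpha )$ in place of $1$
and $\beta +\alpha$, which changes the estimates by $O(1)$. In the
second $b_*$ is doubled. With $a=3$ and $s=0.109\delta_\infty$, the
main term in \eqref{tan} then exceeds
$\frac 12\log\delta_\infty -0.369-2\cdot 2.312$, which is positive for
$\delta_\infty\geq 22000$. The rest of the proof of Theorem 2.1 applies
unchanged.
\end{proof}

We have not been able to exclude non-classical universal lattices of
bounded rank over fields of large degree and smaller root discriminant.
Also, our proof uses compactness, and it does not give explicit values
for $d(r)$ and $d'(r)$.

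\section*{References}

\begingroup\parindent 0pt\parskip 6pt

[Be] C. N. Beli, Universal integral quadratic forms over dyadic local
fields, arXiv preprint (2020).

[BK] V. Blomer and V. Kala, Number fields without $n$-ary universal
quadratic forms, Math. Proc. Cambridge Philos. Soc. 159 (2015),
239--252.

[FK] E. Friedgut and G. Kalai, Every monotone graph property has a
sharp threshold, Proc. Amer. Math. Soc. 124 (1996), 2993--3002.

[Gi] J. Ginibre, General formulation of Griffiths' inequalities,
Comm. Math. Phys. 16 (1970), 310--328.

[GS] G. van der Geer and R. Schoof, Effectivity of Arakelov divisors
and the theta divisor of a number field, Selecta Math. 6 (2000),
377--398.

[HH] Z. He and Y. Hu, On $n$-universal quadratic forms over dyadic
local fields, Sci. China Math. 67 (2024).

[HKK] J. S. Hsia, Y. Kitaoka and M. Kneser, Representations of positive
definite quadratic forms, J. Reine Angew. Math. 301 (1978), 132--141.

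[Ki] B. M. Kim, Universal octonary diagonal forms over some real
quadratic fields, Comment. Math. Helv. 75 (2000), 410--414.

[KKOY] V. Kala, S. D. Kominers, M. Oller and P. Yatsyna, Kitaoka's
Conjecture on universal quadratic forms is true, preprint (2026).
(arXiv:2611.37744)

[KT] J. Katz and L. Trevisan, On the efficiency of local decoding
procedures for error-correcting codes, Proc. 32nd ACM Symposium on
Theory of Computing (2000), 80--86.

[KY] V. Kala and P. Yatsyna, On Kitaoka's conjecture and lifting
problem for universal quadratic forms, Bull. London Math. Soc. 55
(2023), 854--864.

[K+] S. Kudekar, S. Kumar, M. Mondelli, H. D. Pfister,
E. \c{S}a\c{s}o\u{g}lu and R. Urbanke, Reed--Muller codes achieve
capacity on erasure channels, IEEE Trans. Inform. Theory 63 (2017),
4298--4316.

[Lo] S. Louboutin, Explicit bounds for residues of Dedekind zeta
functions, values of $L$-functions at $s=1$, and relative class
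numbers, J. Number Theory 85 (2000), 263--282.

[RS] O. Regev and N. Stephens-Davidowitz, An inequality for Gaussians
on lattices, SIAM J. Discrete Math. 31 (2017), 749--757.

[Si] C. L. Siegel, Sums of $m$th powers of algebraic integers, Ann. of
Math. 46 (1945), 313--339.

[TV] M. A. Tsfasman and S. G. Vl\u{a}du\c{t}, Infinite global fields
and the generalized Brauer--Siegel theorem, Moscow Math. J. 2 (2002),
329--402.

[XZ] F. Xu and Y. Zhang, On indefinite and potentially universal
quadratic forms over number fields. (arXiv:2004.02090)

[Ya] P. Yatsyna, Universal quadratic forms have unbounded rank in every
degree, preprint (2026). (arXiv:2611.39917)

[Zi] R. Zimmert, Ideale kleiner Norm in Idealklassen und eine
Regulatorabsch\"atzung, Invent. Math. 62 (1981), 367--380.

\endgroup

\end{document}
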